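# Global well-posedness of the cubic Schrödinger equation with a white noise potential on the three-dimensional torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal H=-\Delta+\xi$ be the renormalized Anderson Hamiltonian on $\mathbb T^3$, where $\xi$ is spatial white noise. We prove that, almost surely, the defocusing cubic equation $i\partial_tu=\mathcal Hu+|u|^2u$ is globally well-posed in the energy space and in the domain of $\mathcal H$, with unconditional uniqueness. The same holds for all subcubic powers and some supercubic powers. In three dimensions, global well-posedness was previously known only for Hartree nonlinearities. The proof rests on Strichartz estimates for $\mathcal H$ that reach, and slightly pass, the semiclassical time scale.

## 1. Introduction

We study
$$i\partial_tu=\mathcal Hu+f(u),\qquad f(u)=|u|^{p-1}u,\qquad x\in\mathbb T^3. \tag{1.1}$$
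The operator $\mathcal H$ was constructed by Gubinelli, Ugurcan and Zachhuber [GUZ] and by Labbé [L]. We add a random constant so that $\mathcal H\ge1$, which changes solutions only by a phase. The energy space is $\mathcal E=D(\mathcal H^{1/2})$, and the energy is
$$E(u)=\tfrac12\|\mathcal H^{1/2}u\|_2^2+\tfrac1{p+1}\|u\|_{p+1}^{p+1}.$$
An *energy solution* on a compact interval $I$ is a function $u\in L^\infty(I;\mathcal E)\cap C(I;L^2)$ that satisfies (1.1) in $\mathcal E^*$.

### Previous results

On $\mathbb T^2$, the study of (1.1) began with Debussche and Weber [DW], and global well-posedness is known for general polynomial nonlinearities [GUZ, TV, Z]. To my knowledge, the best results in three dimensions are the following.

- [GUZ] proves *local* well-posedness of the cubic equation in $D(\mathcal H)$, with a blow-up alternative.
- De Vecchi, Ji and Zachhuber [DJZ] prove global well-posedness on $\mathbb T^3$ for the *Hartree* nonlinearity $(V*|u|^2)u$ with $0\le V\in W^{\beta,1}$. They need $\beta>17/20$ in $\mathcal E$ and $\beta>0.733$ in $D(\mathcal H)$. Their Strichartz estimates treat a conjugate of $\mathcal H$ as a perturbation of $-\Delta$ of order $\frac32+$. At frequency $N$ this corresponds to the time scale $N^{-3/2}$.
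- On $\mathbb R^3$, Mouzard and Zachhuber [MZ] construct energy solutions for power nonlinearities. They prove uniqueness only for the Hartree equation with $\beta>1/2$.

The cubic equation is the case where $V$ is a Dirac mass. For it, both uniqueness of energy solutions and global existence in $D(\mathcal H)$ were open.

### New results

**Theorem 1.** *Almost surely, the following hold for every $1<p\le3+10^{-4}$.*

1. *For every $u_0\in\mathcal E$ there is a solution $u\in C(\mathbb R;\mathcal E)$ of (1.1) with $u(0)=u_0$. It conserves mass and energy, and it is the only energy solution with this datum on any interval containing $0$.*
2. *The solution map is continuous from $\mathcal E$ to $C([-T,T];\mathcal E)$ for every $T$. For data in a bounded subset of $\mathcal E$,*
$$\|u(t)-v(t)\|_2\le Ce^{C|t|}\|u_0-v_0\|_2 .$$
3. *If $u_0\in D(\mathcal H)$, then $u\in C(\mathbb R;D(\mathcal H))\cap C^1(\mathbb R;L^2)$.*

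Let $\Pi_N=\mathbf 1(\mathcal H\le N^2)$ for dyadic $N\ge1$.

**Theorem 2.** *Almost surely, for every $\varepsilon>0$ there is $C$ such that, for all $N$, all $g\in\operatorname{Ran}\Pi_N$ and all intervals $I$,*
$$\|e^{-it\mathcal H}g\|_{L^2(I;L^r)}\le CN^{\frac12-\frac3r+\varepsilon}\|g\|_2\qquad\text{if } |I|\le N^{-1},\ 6\le r\le\infty, \tag{1.2}$$
$$\|e^{-it\mathcal H}g\|_{L^4(I;L^\infty)}\le CN^{1+\varepsilon}\|g\|_2\qquad\text{if } |I|\le N^{-1+\frac1{200}}. \tag{1.3}$$

Up to $N^\varepsilon$, these are the Euclidean bounds. Estimate (1.2) matches the estimate of Burq, Gérard and Tzvetkov [BGT] for smooth compact manifolds. Because of the factor $N^\varepsilon$, it just misses the cubic equation. The longer time interval in (1.3) closes this gap. The constants $1/200$ and $10^{-4}$ are not optimized, and the proof does not cover the whole range $p<5$.

### Method and credit

The starting point is the method that Chapouto, Li and Oh [CLO] developed for wave equations with noise that is rough in time. They pass to the interaction representation and bound the time-integrated noise in operator norm by a random tensor estimate. They then apply Gubinelli's sewing lemma [G] and transfer the free Strichartz estimates through the atomic spaces of Koch and Tataru [KT].

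Our noise does not depend on time. However, at frequency $L$, its integral over a time $\tau$ in the interaction representation has operator norm about $(L\tau)^{1/2}$. It thus scales like a Brownian driver, and the method applies up to time $1/L$ (Proposition 3.1).

Black, Drogin and Hernández used a related argument for the Dyson series of weakly disordered Schrödinger operators [BDH1]. To pass the time $1/L$, we adapt their idea [BDH2] of combining a priori resolvent bounds with Gaussian concentration and a self-consistent equation (Proposition 3.2).

Section 4 removes the frequency cutoff. Section 5 proves uniqueness, using that the interactions not controlled by Theorem 2 are nonresonant.

## 2. Preliminaries

The torus $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ carries normalized measure, and $e_k(x)=e^{ik\cdot x}$. The noise is $\xi=\sum_k g_ke_k$, where the $g_k$ are standard complex Gaussians, independent except that $g_{-k}=\overline{g_k}$. We write $C^{s-}=\bigcap_{\varepsilon>0}B^{s-\varepsilon}_{\infty,\infty}$.

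Fix a smooth radial $\rho:\mathbb R^3\to[0,1]$ with $\rho=1$ on $\{|x|\le\frac12\}$ and support in $\{|x|\le1\}$. Set $S_K=\rho(D/K)$ and $T_K=1-S_K$.

### The operator

Let
$$X=-\sum_{k\ne0}|k|^{-2}g_ke_k\in C^{\frac12-},\qquad \xi_L=S_L\xi,\qquad X_L=S_LX,$$
$$c_L=\mathbb E|\nabla X_L|^2\lesssim L,\qquad \Theta_L=|\nabla X_L|^2-c_L,\qquad \Theta=\lim_{L\to\infty}\Theta_L\in C^{-1-}.$$
We use the following description of $\mathcal H$, which comes from the construction in [GUZ]; see also [DJZ, §2] and [MO]. Almost surely there are a real function $W$ and a real distribution $Y$ with
$$W-X\in C^{1-},\qquad \Delta W-\xi+\Theta\in C^{-\frac12-},\qquad Y\in C^{-\frac12-}, \tag{2.1}$$
such that $\mathcal E=e^WH^1$ with equivalent norms and, with $a=e^{2W}$,
$$\langle\mathcal He^W\phi,e^W\psi\rangle=\int a\,\nabla\phi\cdot\nabla\bar\psi+Y(\phi\bar\psi),\qquad\phi,\psi\in H^1. \tag{2.2}$$
In particular $\mathcal E\subset L^6$, and the embedding into $L^r$ is compact for $r<6$.

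In the notation of [GUZ, DJZ], whose operator and noise have the opposite sign, $Y$ equals $-e^{2W}(1-\Delta)Z$ plus a multiple of $a$. There $Z\in C^{\frac32-}$, and the resonant product $\nabla W\circ\nabla Z\in C^{0-}$ is part of the enhanced noise. The regularity of $Y$ follows from the identity $a\Delta Z=\operatorname{div}(a\nabla Z)-\nabla a\cdot\nabla Z$, paralinearization and the commutator lemma.

### Standard estimates

For $0<s<1$, the kernel representation of $S_K$ gives
$$\|[T_K,h]\|_{2\to2}\lesssim K^{-s}\|h\|_{C^s}. \tag{2.3}$$
Writing $Y=S_KY+\operatorname{div}(\nabla\Delta^{-1}T_KY)$ gives, for $K\ge1$,
$$|Y(\phi\bar\psi)|\lesssim_\varepsilon K^{\frac12+\varepsilon}\|\phi\|_2\|\psi\|_2+K^{-\frac12+\varepsilon}\big(\|\nabla\phi\|_2\|\psi\|_2+\|\phi\|_2\|\nabla\psi\|_2\big). \tag{2.4}$$
Poisson summation, the Euclidean dispersive estimate and nonstationary phase give
$$\|S_K^2e^{it\Delta}\|_{1\to\infty}\lesssim\min\big(K^3,\ |t|^{-3/2}(1+K|t|)^3\big). \tag{2.5}$$
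If $g$ has frequencies $|n|\le3L$, then by [BGT]
$$\|e^{it\Delta}g\|_{L^2([0,1/L];L^6)}\lesssim\|g\|_2. \tag{2.6}$$
Finally, a centered Gaussian Hermitian $d\times d$ matrix $\mathbf X$ satisfies [T]
$$\mathbb P(\|\mathbf X\|\ge\lambda)\le2d\exp\big(-\lambda^2/(2\|\mathbb E\mathbf X^2\|)\big). \tag{2.7}$$
This serves as our first-order random tensor estimate.

## 3. The truncated operator

Let $L$ be large and $P=\mathbf 1(|D|\le3L)$. On $\operatorname{Ran}P$ define
$$A_0=-\Delta,\qquad V=P\xi_LP,\qquad A=A_0+V.$$
Operators on $\operatorname{Ran}P$ are extended by zero to $L^2$. An event has *overwhelming probability* if its complement has probability $O_m(L^{-m})$ for every $m$.

**Proposition 3.1.** *For every $\varepsilon>0$, with overwhelming probability,*
$$\|\xi_L\|_\infty\le L^{\frac32+\varepsilon},\qquad \|e^{-itA}g\|_{L^2([0,1/L];L^6)}\le L^\varepsilon\|g\|_2\quad\text{for all } g\in\operatorname{Ran}P. \tag{3.1}$$

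*Proof.* The first bound is the usual bound for a Gaussian trigonometric polynomial with pointwise variance $O(L^3)$. We may therefore assume $\|V\|\le L^2$.

*The driver.* Let $\mathbf X(\tau)=\int_0^\tau e^{isA_0}Ve^{-isA_0}ds$ for $0<\tau\le1$. The matrix $\mathbb E\mathbf X(\tau)^2$ is diagonal in the Fourier basis. A sphere $|m|^2=j\le9L^2$ contains $O(L^{1+\varepsilon})$ lattice points. Hence the $n$th diagonal entry is at most
$$\sum_{|m|\le3L}\min\Big(\tau,\frac2{\big||m|^2-|n|^2\big|}\Big)^2\lesssim L^{1+\varepsilon}\tau .$$
Choose $J$ with $L^3\le2^J<2L^3$, and set $\tau_j=2^{-j}/L$. By (2.7), with overwhelming probability,
$$\|\mathbf X(\tau_j)\|\le x_j:=L^\varepsilon2^{-j/2},\qquad0\le j\le J.$$

*Sewing.* Let $\Gamma(t)=e^{itA_0}e^{-itA}$. Then
$$\Gamma(s+\tau)=e^{isA_0}\Gamma(\tau)e^{-isA_0}\Gamma(s),\qquad \mathbf X(s+\tau)=e^{isA_0}\mathbf X(\tau)e^{-isA_0}+\mathbf X(s). \tag{3.2}$$
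Put $d_j=\|\Gamma(\tau_j)-1\|$ and $r_j=\|\Gamma(\tau_j)-1+i\mathbf X(\tau_j)\|$. By (3.2) and Duhamel's formula,
$$d_j\le x_j+r_j,\qquad r_{j-1}\le2r_j+d_j^2,\qquad r_J\le(L^2\tau_J)^2\le x_J^2.$$
Since $x_{j-1}^2=2x_j^2$, the inequality $r_j\le x_j$ implies $r_{j-1}/x_{j-1}^2\le r_j/x_j^2+2$. By downward induction, $r_j\le(2J+1)x_j^2\le x_j$ for all $j$ with $(2J+1)x_j\le1$. For the other $j$, unitarity gives $d_j\le2$. In all cases
$$d_j\le2(2J+1)x_j .$$

*Transference.* For $t\in[0,1/L)$ let $t_j=\tau_j\lfloor t/\tau_j\rfloor$, and write
$$\Gamma(t)=1+\sum_{j=1}^J\big(\Gamma(t_j)-\Gamma(t_{j-1})\big)+\big(\Gamma(t)-\Gamma(t_J)\big).$$
Apply this to a unit vector $g$, and then apply $e^{-itA_0}$. On each of $2^j$ intervals, the $j$th term is a free wave, whose $L^2$ norm is at most $d_j$ by (3.2). By (2.6), this term has $L^2_tL^6_x$ norm $O(2^{j/2}d_j)=O(JL^\varepsilon)$.

The last term has $L^2$ norm at most $L^2\tau_J\le L^{-2}$, so it is negligible by Bernstein's inequality. The total is $O(J^2L^\varepsilon)$, and we rename $\varepsilon$. ∎

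The next result shows that waves cannot refocus with full strength, even for times somewhat longer than $1/L$.

**Proposition 3.2.** *Let $L$ run through a geometric sequence tending to infinity. Almost surely, for every $\varepsilon>0$, all $1\le K\le L/2$ and all $|t|\le L^{-19/20}$,*
$$\|S_Ke^{-itA}S_K\|_{1\to\infty}\le C\min(K^3,|t|^{-3/2})+C_{\omega,\varepsilon}L^{3-\frac1{20}+\varepsilon}. \tag{3.3}$$

*Proof.* Set $\delta=1/20$, $\eta=L^{1-\delta}$ and $z=\lambda+i\eta$ with $\lambda\in\mathbb R$. Let
$$G=(A-z)^{-1},\qquad G_0=(A_0-z)^{-1},\qquad M=\mathbb EG.$$
Fix a small $\varepsilon>0$. The estimates in Steps 1–4 are uniform in $\lambda$.

*Step 1: a priori bounds.* Let $\mathcal G$ be the set of vectors $(g_k)_{|k|\le L}$ for which (3.1) holds. On $\mathcal G$, consider a spectral projection $Q=\mathbf 1_{[\nu,\nu+L)}(A)$. On its range, the operator $L\int_0^{1/L}e^{-it(A-\nu)}dt$ has an inverse of norm at most $1/\cos1$. Thus (3.1) and Cauchy–Schwarz give $\|Q\|_{2\to6}\lesssim L^{1/2+\varepsilon}$.

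Interpolation and Bernstein's inequality then give
$$\|Q\|_{2\to4}\lesssim L^{\frac38+\varepsilon},\qquad\|Q\|_{1\to2}=\|Q\|_{2\to\infty}\lesssim L^{1+\varepsilon},\qquad\operatorname{rank}Q\lesssim L^{2+2\varepsilon}.$$
The spectrum of $A$ is covered by $O(L)$ disjoint windows of this type, and $\sum_Q\|QG\|\lesssim\eta^{-1}+L^{-1}\log L\lesssim\eta^{-1}$. Hence, on $\mathcal G$,
$$\|G\|_{1\to4}+\|G^*\|_{1\to4}\lesssim L^{\frac38+\delta+C\varepsilon},\qquad\operatorname{tr}|G|\lesssim L^{1+\delta+C\varepsilon}. \tag{3.4}$$

*Step 2: concentration.* Take two points of $\mathcal G$, with resolvents $G$ and $G'$. Let $h=\sum_{|k|\le L}(g_k-g_k')e_k$. The Euclidean distance between the two points, in real standard Gaussian coordinates, is $\|h\|_2$. The resolvent identity, Hölder's inequality and (3.4) give
$$|G(x,y)-G'(x,y)|\le\|G^*\|_{1\to4}\|S_Lh\|_2\|G'\|_{1\to4}\lesssim L^{\frac34+2\delta+C\varepsilon}\|h\|_2.$$

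Extend the real and imaginary parts of $G(x,y)$ from $\mathcal G$ to Lipschitz functions on the whole Gaussian space, with the same constant. Since $|G(x,y)|\lesssim L^3$ always, we may take the extensions to be $O(L^3)$. They agree with $G(x,y)$ with overwhelming probability. Gaussian concentration therefore gives, for every finite $m$,
$$\|G(x,y)-M(x,y)\|_{L^m(\Omega)}\lesssim_m L^{\frac34+2\delta+C\varepsilon}.$$
The kernel is a trigonometric polynomial of degree $O(L)$ on $\mathbb T^6$. Bernstein's inequality with $m$ large yields
$$\mathbb E\|G-M\|_{1\to\infty}\lesssim L^{\frac34+2\delta+C\varepsilon}. \tag{3.5}$$

*Step 3: the self-consistent equation.* By translation invariance, $M$ is a Fourier multiplier. Its symbol has $\operatorname{Im}M(n)\ge0$, and by (3.4),
$$\sum_n|M(n)|\lesssim B:=L^{1+\delta+C\varepsilon}.$$
Define $\mathcal S[F]=\sum_k\rho(k/L)^2Pe_kFe_{-k}P$. Between the two projections, this operator has kernel $F(x,y)\sum_k\rho(k/L)^2e_k(x-y)$. The last sum is bounded in $L^1$, so Schur's test gives $\|\mathcal S[F]\|_{2\to2}\lesssim\|F\|_{1\to\infty}$.

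Gaussian integration by parts gives $\mathbb E[VG]=-\mathbb E[\mathcal S[G]G]$. Taking expectations in $(A_0-z)G+VG=1$, we obtain
$$(A_0-z-\Sigma)M=1+R,\qquad\Sigma=\mathcal S[M],\qquad R=\mathbb E\big[\mathcal S[G-M]G\big].$$
Both $\Sigma$ and $R$ are Fourier multipliers. By (3.5) and $\|G\|\le\eta^{-1}$, we have $\|R\|\lesssim L^{-\frac14+3\delta+C\varepsilon}\ll1$. The symbol of $\Sigma$ is the restriction of
$$\Sigma(\nu)=\sum_m\rho\big((\nu-m)/L\big)^2M(m),\qquad\nu\in\mathbb R^3,$$
which satisfies $\operatorname{Im}\Sigma\ge0$ and $|\partial^\alpha\Sigma|\lesssim BL^{-|\alpha|}$. Let $M_1=(A_0-z-\Sigma)^{-1}$. Then $M-M_1=MR(1+R)^{-1}$, so
$$\|M-M_1\|_{1\to\infty}\lesssim B\|R\|\lesssim L^{\frac34+4\delta+C\varepsilon}. \tag{3.6}$$

*Step 4: removing $\Sigma$.* We have
$$S_L(M_1-G_0)S_L=i\int_0^\infty e^{isz}\,m_s(D)\,S_L^2e^{is\Delta}\,ds,\qquad m_s(\nu)=(e^{is\Sigma(\nu)}-1)\rho\Big(\frac\nu{2L}\Big).$$
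The convolution kernel of $m_s(D)$ has $L^1$ norm at most $C\|m_s(L\,\cdot)\|_{H^2(\mathbb R^3)}\lesssim sB(1+sB)$. By (2.5),
$$\|S_L(M_1-G_0)S_L\|_{1\to\infty}\lesssim\int_0^\infty e^{-\eta s}s^{-\frac12}B(1+sB)(1+Ls)^3ds\lesssim L^{\frac12+\frac{13}2\delta+C\varepsilon}.$$
Together with (3.5), (3.6) and $\delta=1/20$, this gives
$$\mathbb E\|S_L(G-G_0)S_L\|_{1\to\infty}\lesssim L^{1-\frac1{20}+C\varepsilon}. \tag{3.7}$$

*Step 5: return to time.* For $0<t\le1/\eta$, Fourier inversion gives
$$e^{-itA}-e^{-itA_0}=\frac1{2\pi i}\int_{\mathbb R}e^{-itz}(G-G_0)\,d\lambda,\qquad|e^{-itz}|\le e.$$
Multiply by $S_L$ on both sides. By (3.7), Markov's inequality and Borel–Cantelli, the range $|\lambda|\le20L^2$ almost surely contributes $O(L^{3-1/20+C\varepsilon})$ to the $L^1\to L^\infty$ norm, uniformly in $t$.

Almost surely, (3.1) holds for all large $L$. For $|\lambda|>20L^2$ we then have $\|G-G_0\|_{1\to\infty}\lesssim L^3\|V\|\lambda^{-2}$, so this range contributes $O(L^{5/2+\varepsilon})$.

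Finally, $S_K=S_KS_L$. By (2.5), the free kernel is at most $C\min(K^3,|t|^{-3/2})+CL^2$ in the stated range. Negative times follow by taking adjoints. ∎

## 4. Removing the truncation

From now on constants may depend on the realization of the noise. We write $\alpha\lessapprox\beta$ if $\alpha\le C_\varepsilon N^\varepsilon\beta$ for every $\varepsilon>0$, where $N$ is the frequency parameter of the estimate. In this section $N$ is a large dyadic number and $N_1=N\log N$.

We use the following elliptic estimate. If $h\in C^{\frac12-}$ is bounded below by a positive constant, $\phi\in H^1$ and $-\operatorname{div}(h\nabla\phi)=F$, then
$$\|T_K\nabla\phi\|_2\le C_\varepsilon K^{-\frac12+\varepsilon}\|\nabla\phi\|_2+C\|T_KF\|_{H^{-1}}. \tag{4.1}$$
To prove it, apply $T_K$ to the equation, test against $T_K\phi$, and use (2.3).

**Lemma 4.1.** *Let $u=e^W\phi\in\operatorname{Ran}\Pi_N$ with $\|u\|_2=1$. For $K\ge N_1/4$,*
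$$\|T_K\nabla\phi\|_2\lesssim_\varepsilon NK^{-\frac12+\varepsilon},\qquad\|T_Ku\|_2\lesssim_\varepsilon K^{-\frac12+\varepsilon}. \tag{4.2}$$
*For $2\le r\le\infty$,*
$$\|T_{N_1}u\|_r\lessapprox N^{1-\frac3r},\qquad\|u\|_r\lessapprox N^{\frac32-\frac3r}. \tag{4.3}$$

*Proof.* We have $\|\nabla\phi\|_2\lesssim N$ and
$$-\operatorname{div}(a\nabla\phi)=a\phi_1-Y\phi,\qquad\phi_1=e^{-W}\mathcal Hu. \tag{4.4}$$
Let $\sigma$ be the supremum of $\|T_K\nabla\phi\|_2$ over all such $u$. Since $\mathcal Hu\in\operatorname{Ran}\Pi_N$ has norm at most $N^2$, (2.3) gives
$$\|T_K(a\phi_1)\|_{H^{-1}}\le C_\varepsilon N^2K^{-\frac32+\varepsilon}+C(N/K)^2\sigma .$$
By (2.4) and duality, $\|T_K(Y\phi)\|_{H^{-1}}\lesssim K^{-1/2+\varepsilon}$. Thus (4.1) gives $\sigma\le C_\varepsilon NK^{-1/2+\varepsilon}+C(N/K)^2\sigma$. For large $N$ we absorb the last term. This proves the first bound in (4.2), and the second follows from (2.3).

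Let $K=N_1/4$. Bernstein's inequality and dyadic summation give $\|T_K\phi\|_r\lessapprox N^{1-3/r}$ for $2\le r<\infty$.

For $r=\infty$, write $Y=\operatorname{div}F+c$ with $F$ bounded and $c$ constant. Then $Y\phi=\operatorname{div}(F\phi)-F\cdot\nabla\phi+c\phi$. So (4.4) is a uniformly elliptic divergence-form equation with bounded coefficients and a source of size $O(N^2)$ in $L^2$. The De Giorgi–Nash–Moser estimate [GT, Theorem 8.24] gives $\|\phi\|_{C^s}\lesssim N^2$ for some $s>0$. Interpolating with the $L^r$ bound for $r$ large gives $\|T_K\phi\|_\infty\lessapprox N$.

Finally, by Fourier support,
$$T_{N_1}u=T_{N_1}\big(e^WT_K\phi+(T_Ke^W)S_K\phi\big),$$
and $\|T_Ke^W\|_\infty\lessapprox N^{-1/2}$. Bernstein's inequality now gives both bounds in (4.3). ∎

Fix $0<\kappa\le1/100$. Let $L=N^{1+\kappa}$, let $A$ be as in Section 3, and set
$$A'=A+c_L,\qquad\Pi'=\mathbf 1(A\le4N_1^2).$$

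**Proposition 4.2.** *Almost surely,*
$$\|(1-\Pi')\Pi_N\|\lessapprox N^{-\frac12+\frac{3\kappa}2},\qquad\|(\Pi'\mathcal H-A'\Pi')\Pi_N\|\lessapprox N^{1-\frac\kappa2}. \tag{4.5}$$

*Proof.* *Step 1: Fourier localization of $\Pi'$.* We have $\|V\|\le\|\xi_L\|_\infty\lessapprox L^{3/2}$, which is much smaller than $N^2$.

The operator $Q=(P-\Pi')\mathbf 1(|D|\le N_1)$ satisfies $\|AQ-QA_0\|\le\|V\|$. Hence $4N_1^2\|Q\|\le N_1^2\|Q\|+\|V\|$. With (4.2), this proves the first bound in (4.5).

For $K\ge3N_1$, the same argument applied to $\mathbf 1(|D|>K)\Pi'$ gives
$$\|\mathbf 1(|D|>K)\Pi'\|\lesssim K^{-2}\|\xi_L\|_\infty\,\|\mathbf 1(|D|>K-L)\Pi'\|. \tag{4.6}$$
Here we used that $\xi_L$ has frequencies at most $L$. Taking $K=L$ and then $K=2L$ yields $\|\mathbf 1(|D|>2L)\Pi'\|\lessapprox L^{-1}$.

Let $\mathcal H_L=-\Delta+\xi_L+c_L$. It follows that every unit vector $v\in\operatorname{Ran}\Pi'$ satisfies
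$$\|\mathcal H_Lv-A'v\|_2\lessapprox L^{\frac12},\qquad\|A'v\|_2\lessapprox N^2,\qquad\|\nabla v\|_2\lessapprox N,\qquad\|T_{L/8}v\|_2\lessapprox L^{-\frac12}. \tag{4.7}$$

*Step 2: the form of $\mathcal H_L$.* Put $W_L=S_LW$ and $a_L=e^{2W_L}$. By integration by parts, (2.2) holds with $(\mathcal H,W,a,Y)$ replaced by $(\mathcal H_L,W_L,a_L,Y_L)$, where
$$Y_L=a_L\big(\xi_L+c_L-\Delta W_L-|\nabla W_L|^2\big).$$
By (2.1), $\|\nabla X_L\|_\infty\lessapprox L^{1/2}$ and $\|\nabla(W_L-X_L)\|_\infty\lessapprox1$. Using also the second condition in (2.1), we get
$$\|Y_L-a_LD_L\|_\infty\lessapprox L^{\frac12},\qquad D_L:=S_L\Theta-\Theta_L. \tag{4.8}$$
The stationary field $D_L$ has frequencies $|q|\le2L$, and
$$\widehat{D_L}(q)=-\sum_{\substack{k+l=q\\k,l\ne0}}\frac{k\cdot l}{|k|^2|l|^2}\big(\rho(q/L)-\rho(k/L)\rho(l/L)\big)\big(g_kg_l-\mathbb Eg_kg_l\big).$$
The summand vanishes when $|k|,|l|\le L/4$. Therefore
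$$\mathbb E|\widehat{D_L}(q)|^2\lesssim\sum_{l\ne0}|l|^{-2}\max(|l|,L)^{-2}\lesssim L^{-1},$$
and $\mathbb E|S_KD_L(x)|^2\lesssim K^3/L$. Hypercontractivity, Bernstein's inequality and Borel–Cantelli give, almost surely,
$$\|D_L\|_\infty\lessapprox L,\qquad\|S_{24N_1}D_L\|_\infty\lessapprox N^{\frac32}L^{-\frac12}. \tag{4.9}$$

Write a unit vector $v\in\operatorname{Ran}\Pi'$ as $e^{W_L}\psi$. Then $\|\nabla\psi\|_2\lessapprox N$ and
$$-\operatorname{div}(a_L\nabla\psi)=F:=e^{W_L}\mathcal H_Lv-Y_L\psi.$$
Since $A'v\in\operatorname{Ran}\Pi'$, estimates (2.3) and (4.7)–(4.9) give $\|T_{L/8}F\|_2\lessapprox N^2L^{-1/2}+L$. By (4.1),
$$\|T_{L/8}\nabla\psi\|_2\lessapprox NL^{-\frac12}. \tag{4.10}$$

*Step 3: comparison of the forms.* Take unit vectors $u=e^W\phi\in\operatorname{Ran}\Pi_N$ and $v=e^{W_L}\psi\in\operatorname{Ran}\Pi'$. Let $U=W-W_L$. Subtracting the two form identities gives
$$\begin{aligned}\langle\mathcal Hu,v\rangle-\langle u,\mathcal H_Lv\rangle={}&-\langle\mathcal Hu,(e^U-1)v\rangle+\langle(e^{-U}-1)u,\mathcal H_Lv\rangle\\&+\int(e^{2U}-1)a_L\nabla\phi\cdot\nabla\bar\psi+Y(\phi\bar\psi)-\int Y_L\phi\bar\psi .\end{aligned} \tag{4.11}$$
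By (4.7), we may replace $\mathcal H_Lv$ by $A'v$ at a cost $\lessapprox L^{1/2}$.

We have $\|U\|_\infty\lessapprox L^{-1/2}$. So in the first three terms, linearizing the exponentials costs $\lessapprox N^2/L$. Since $U$ has frequencies at least $L/2$,
$$\Big|\int Uh_1h_2\Big|\lessapprox L^{-\frac12}\big(\|T_{L/8}h_1\|_2\|h_2\|_2+\|h_1\|_2\|T_{L/8}h_2\|_2\big).$$
Apply this to the pairs $(\mathcal Hu,\bar v)$, $(u,\overline{A'v})$ and $(a_L\nabla\phi,\nabla\bar\psi)$. By (4.2), (4.7), (4.10) and (2.3), each linearized term is also $\lessapprox N^2/L$.

The fourth term is $\lessapprox N^{1/2}$, by (2.4) with $K=N$.

For the last term, note that $a_L\phi\bar\psi=e^{-U}u\bar v$. By (4.8) and (4.9), $\int Y_L\phi\bar\psi$ differs from $\int D_Lu\bar v$ by $\lessapprox L^{1/2}$. Split $u$ and $v$ with $S_{6N_1}+T_{6N_1}$. The product of the low parts has frequencies at most $12N_1$. The high parts are $\lessapprox L^{3/2}N^{-2}$ in $L^2$, by (4.2) and (4.6). Thus (4.9) gives
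$$\Big|\int D_Lu\bar v\Big|\lessapprox N^{\frac32}L^{-\frac12}+L^{\frac52}N^{-2}\lesssim N^{1-\frac\kappa2}.$$
Altogether $|\langle\mathcal Hu,v\rangle-\langle u,A'v\rangle|\lessapprox N^{1-\kappa/2}$, which is the second bound in (4.5). ∎

### Proof of Theorem 2

It suffices to treat large $N$. Let $u(t)=e^{-it\mathcal H}g$ with $g\in\operatorname{Ran}\Pi_N$ and $\|g\|_2=1$, and let $y=\Pi'u$. By (4.3), (4.5) and Bernstein's inequality, uniformly in $t$,
$$\|u-S_{N_1}y\|_r\lessapprox N^{1-\frac3r+\frac{3\kappa}2},\qquad\|(i\partial_t-A')y\|_2\lessapprox N^{1-\frac\kappa2}. \tag{4.12}$$

On an interval of length $1/L$, Duhamel's formula and (3.1) give $\|y\|_{L^2L^6}\lessapprox1$. An interval $I$ of length $1/N$ is covered by $O(N^\kappa)$ such intervals. Hence, for $r\ge6$,
$$\|u\|_{L^2(I;L^r)}\lessapprox N^{\frac12-\frac3r+\frac{3\kappa}2}.$$
Letting $\kappa\to0$ along a sequence proves (1.2).

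For (1.3), take $\kappa=1/100$ and $|I|=N^{-1+\kappa/2}$, so that $L^{-1}\le|I|\le L^{-19/20}$. By (4.12) and Duhamel's formula, it suffices to show that, for unit vectors $h\in\operatorname{Ran}P$,
$$\int_IF^4\,dt\lessapprox N^4,\qquad F(t)=\|S_{N_1}e^{-itA}h\|_\infty.$$
We use the level set argument of Bourgain [B]. By Bernstein's inequality and (3.1),
$$F\lesssim N_1^{3/2},\qquad\int_IF^2\,dt\lessapprox NL|I|.$$
Let $E_\lambda=\{t\in I:F(t)>\lambda\}$. Choose measurably a point $x(t)$ where the supremum defining $F(t)$ is attained. Multiply the value there by a unimodular factor that makes it positive, and integrate over $E_\lambda$. Cauchy–Schwarz in $L^2_x$ and (3.3) give
$$\lambda^2|E_\lambda|^2\le\iint_{E_\lambda^2}\|S_{N_1}e^{-i(t-s)A}S_{N_1}\|_{1\to\infty}\,ds\,dt\le CN_1|E_\lambda|+\Lambda|E_\lambda|^2,$$
where $\Lambda\lessapprox L^{3-1/20}$. Thus $|E_\lambda|\lesssim N_1\lambda^{-2}$ when $\lambda^2\ge2\Lambda$. Summing over dyadic levels,
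$$\int_IF^4\,dt\lesssim\Lambda\int_IF^2\,dt+N_1^4\lessapprox NL^{4-\frac1{20}}|I|+N^4.$$
The first term on the right equals $N^{3.9945}$. This proves (1.3). ∎

## 5. The nonlinear equation

Set $\gamma=1/800$ and $\mu=\max(0,\frac{p-3}2)\le5\cdot10^{-5}$. From now on we use the spectral decomposition
$$u_{\le K}=\Pi_Ku,\qquad u_K=(\Pi_K-\Pi_{K/2})u,\qquad \Pi_{1/2}=0.$$

**Proposition 5.1.** *For every $R$ there is $T>0$ with the following property. If $u,v$ are energy solutions on $I=[0,t_0]$, with $t_0\le T$ and with $\mathcal E$ norms at most $R$, then*
$$\|u-v\|_{L^\infty(I;L^2)}\le2\|u(0)-v(0)\|_2.$$

*Proof.* Assume $T\le1$. All space-time norms are over $I$, and constants may depend on $R$ and $p$, but not on $I$. Put $w=u-v$ and $m=\|w\|_{L^\infty L^2}$.

*Step 1: Strichartz bounds for solutions.* Suppose that $e^{-it\mathcal H}\Pi_K$ maps $L^2$ to $L^qL^r$ with norm at most $B$ on intervals of length $\tau\le1$. Let $y$ take values in $\operatorname{Ran}\Pi_K$. Applying Duhamel's formula on each such interval and summing gives
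$$\|y\|_{L^qL^r}\lesssim B\tau^{-\frac1q}\big(\|y\|_{L^\infty L^2}+\tau\|(i\partial_t-\mathcal H)y\|_{L^qL^2}\big). \tag{5.1}$$
The dual form of (4.3) is $\|\Pi_K\|_{s\to2}\lessapprox K^{3/s-3/2}$ for $1\le s\le2$. With Hölder's inequality and $\mathcal E\subset L^6$, it gives
$$\|\Pi_Kf(u)\|_2\lessapprox K^\mu,\qquad\|\Pi_K(f(u)-f(v))\|_2\lessapprox K^{1+\mu}m. \tag{5.2}$$
Also $\|u_K\|_2\lesssim K^{-1}$, so $\|u_{\le K}\|_\infty\lessapprox K^{1/2}$.

Call $(q,r)$ admissible if $\frac2q+\frac3r=\frac32$ and $2\le r\le6$. Apply (5.1) with $\tau=1/K$, using (1.2) and its interpolation with unitarity. For admissible pairs we obtain
$$\|u_K\|_{L^qL^r}\lessapprox K^{\frac1q-1+\mu},\qquad\|w_{\le K}\|_{L^qL^r}\lessapprox K^{\frac1q+\mu}m,\qquad\|u_K\|_{L^2L^\infty}\lessapprox K^\mu. \tag{5.3}$$

We next show that
$$\|f(u)_K\|_{L^4L^2}\lesssim K^{-1/20}. \tag{5.4}$$
Take a dyadic $K'\sim K^{1/4}$. Interpolating the $L^2L^6$ bound in (5.3) with the $L^\infty L^6$ bound gives $\|u-u_{\le K'}\|_{L^4L^6}\lessapprox K^{-1/16+\mu}$. So $f(u)-f(u_{\le K'})$ obeys the same bound in $L^4L^{6/p}$. It contributes $\lessapprox K^{-1/16+2\mu}$ to (5.4).

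Now write $u_{\le K'}=e^W\phi$. Then $f(u_{\le K'})=e^Wh$ with $h=e^{(p-1)W}f(\phi)$. Functions in $C^{\frac12-}$ are multipliers on $H^{1/3}$, so
$$\|h\|_{H^{1/3}}\lesssim\|\phi\|_\infty^{p-1}\|\phi\|_{H^1}\lessapprox K^{\frac14+\mu}.$$
Interpolation between $L^2$ and $\mathcal E=e^WH^1$ gives $\|(e^Wh)_K\|_2\lesssim K^{-1/3}\|h\|_{H^{1/3}}$. This proves (5.4).

By (1.3), (5.4) and (5.1) with $\tau=K^{-199/200}$, followed by dyadic summation,
$$\|u_{\le K}\|_{L^4L^\infty}\lessapprox K^{\frac14-\gamma}. \tag{5.5}$$
All the bounds for $u$ also hold for $v$.

*Step 2: the $L^2$ identity.* Write $\mathbf u=(u,v)$. Since $\partial_zf$ is real,
$$\frac d{dt}\|w\|_2^2=2\operatorname{Im}\int b(\mathbf u)\,\bar w^2,\qquad b(\mathbf u)=\int_0^1\partial_{\bar z}f\big(v+\theta(u-v)\big)\,d\theta. \tag{5.6}$$
This is justified because $w\in L^\infty\mathcal E\cap W^{1,\infty}\mathcal E^*$. We have $|b(\mathbf u)|\lesssim|\mathbf u|^{p-1}$ and
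$$|b(\mathbf u)-b(\mathbf u')|\lesssim\begin{cases}|\mathbf u-\mathbf u'|^{p-1},&p\le2,\\|\mathbf u-\mathbf u'|\,(|\mathbf u|+|\mathbf u'|)^{p-2},&p\ge2.\end{cases} \tag{5.7}$$
For $p\ge2$ we shall use $|\mathbf u|^{p-2}\le1+|\mathbf u|\,\|\mathbf u\|_\infty^{2\mu}$.

Let $z_N=w_{\le N}+w_{\le N/2}$ and $\zeta_N=w_Nz_N=w_{\le N}^2-w_{\le N/2}^2$. We claim that, for some $c=c(p)>0$,
$$\Big|\int_I\!\int b(\mathbf u)\,\bar\zeta_N\Big|\lesssim N^{-c}m^2. \tag{5.8}$$
Choose a dyadic $K_0\sim N^{1-\gamma}$, and write
$$b(\mathbf u)=b_0+\sum_{K>K_0}\beta_K,\qquad b_0=b(\mathbf u_{\le K_0}),\qquad\beta_K=b(\mathbf u_{\le K})-b(\mathbf u_{\le K/2}).$$
At each time the series converges in $L^{6/(p-1)}$, with uniformly bounded partial sums.

*Step 3: the terms $\beta_K$.* If $p\ge2$, use the admissible pair $(4,3)$ together with (5.5) and (5.7):
$$\|\beta_K\|_{L^2L^3}\lessapprox K^{-\frac34+\mu}K^{\frac14-\gamma+\mu},\qquad\|\zeta_N\|_{L^2L^{3/2}}\lessapprox N^{\frac12+2\mu}m^2.$$
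The sum over $K>K_0$ contributes $\lessapprox N^{-\gamma/2+\gamma^2+4\mu}m^2$ to (5.8). This exponent is negative.

If $p<2$, then $\mu=0$. Use the pair $(2,6)$ for $\mathbf u_K$, and the admissible pair with $q=8/(p-1)$ for $w$. For the latter, $\frac2r+\frac{p-1}6=1$. We get
$$\|\beta_K\|_{L^{2/(p-1)}L^{6/(p-1)}}\lessapprox K^{-\frac{p-1}2},\qquad\|\zeta_N\|_{L^{q/2}L^{r/2}}\lessapprox N^{\frac{p-1}4}m^2.$$
Hölder's inequality in time applies because $\frac{p-1}2+\frac2q\le1$. The sum contributes $\lessapprox N^{-(p-1)(\frac14-\frac\gamma2)}m^2$.

*Step 4: the nonresonant term $b_0$.* We use a normal form argument: $\zeta_N$ oscillates at time frequency about $N^2$, while $b_0$ varies more slowly.

Choose a Schwartz function $k$ with $\int k(s)e^{-is\lambda}ds=i/\lambda$ for $\lambda\in[\frac14,2]$. Set
$$\Psi(t)=\int_{\mathbb R}k(N^2s)\,\big(e^{-is\mathcal H}w_N(t)\big)\big(e^{-is\mathcal H}z_N(t)\big)\,ds.$$
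If $\lambda$ and $\lambda'$ are eigenvalues occurring in $w_N$ and $z_N$, then $\lambda+\lambda'\in[N^2/4,2N^2]$. The integral multiplies the product of the corresponding eigenfunctions by $i/(\lambda+\lambda')$. Differentiating in $t$ and using (5.2) and Cauchy–Schwarz, we find
$$\|\Psi\|_{L^\infty L^1}\lesssim N^{-2}m^2,\qquad\|\zeta_N-\partial_t\Psi\|_{L^\infty L^1}\lessapprox N^{-1+\mu}m^2. \tag{5.9}$$

The function $K^{-2}\mathcal H\mathbf u_K$ obeys the last bound in (5.3), by the same proof. With the equation, (4.3) and (5.2), this gives
$$\|\partial_t\mathbf u_{\le K_0}\|_{L^2L^\infty}\lessapprox K_0^{2+\mu}.$$
Extend $\mathbf u_{\le K_0}$ to be constant in time after $t_0$. For $0\le s\le N^{-2}$,
$$\|\mathbf u_{\le K_0}(\cdot+s)-\mathbf u_{\le K_0}\|_{L^2L^\infty}\lessapprox N^{-2\gamma+\mu}.$$
By (5.3) and (5.7), $\|b_0(\cdot+s)-b_0\|_{L^1L^\infty}$ is $\lessapprox N^{-2\gamma(p-1)}$ if $p\le2$, and $\lessapprox N^{-2\gamma+3\mu}$ if $p\ge2$.

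Hence the time average $b_1=N^2\int_0^{N^{-2}}b_0(\cdot+s)\,ds$ satisfies
$$\|b_0-b_1\|_{L^1L^\infty}+N^{-2}\|\partial_tb_1\|_{L^1L^\infty}\lesssim N^{-c},\qquad\|b_1\|_{L^\infty L^\infty}\lessapprox N^{1-\gamma+\mu}. \tag{5.10}$$
Integration by parts gives
$$\int_I\!\int b_0\bar\zeta_N=\int_I\!\int(b_0-b_1)\bar\zeta_N+\int_I\!\int b_1\overline{(\zeta_N-\partial_t\Psi)}-\int_I\!\int\partial_tb_1\,\bar\Psi+\Big[\int b_1\bar\Psi\Big]_0^{t_0}.$$
We have $\|\zeta_N\|_{L^\infty L^1}\lesssim m^2$ and $2\mu<\gamma$. So by (5.9) and (5.10), every term is $O(N^{-c}m^2)$ for some $c>0$. This proves (5.8).

*Step 5: conclusion.* Estimate (5.8) also holds on each subinterval $[0,t]$. For a dyadic $N_0$, we have $w^2=w_{\le N_0}^2+\sum_{N>N_0}\zeta_N$ in $L^3$, and
$$\Big|\int b(\mathbf u)\,\overline{w_{\le N_0}}^{\,2}\Big|\le\|b(\mathbf u)\|_{3/2}\|w_{\le N_0}\|_6^2\lesssim N_0^2m^2.$$
Integrating (5.6) therefore gives
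$$m^2\le\|w(0)\|_2^2+C\big(TN_0^2+N_0^{-c}\big)m^2.$$
Choose $N_0$ large and then $T$ small. ∎

### Proof of Theorem 1

*Existence and uniqueness.* The Galerkin equations
$$i\partial_tu^N=\mathcal Hu^N+\Pi_Nf(u^N),\qquad u^N(0)=\Pi_Nu_0, \tag{5.11}$$
are finite-dimensional and conserve mass and energy. Their solutions are global and bounded in $L^\infty\mathcal E\cap W^{1,\infty}\mathcal E^*$.

The embedding $\mathcal E\subset L^{p+1}$ is compact, so a subsequence converges in $C_{\rm loc}(\mathbb R;L^{p+1})$. The limit $u$ is a global energy solution with conserved mass and $E(u(t))\le E(u_0)$. Proposition 5.1 and time reversal give uniqueness.

Restarting the construction at time $t$ and using uniqueness gives $E(u_0)\le E(u(t))$, so the energy is conserved. Iterating Proposition 5.1 gives the $L^2$ Lipschitz bound in part 2.

*Continuity.* Let $u_0^n\to u_0$ in $\mathcal E$ and $t_n\to t$. By the Lipschitz bound and the energy bound, $u^n(t_n)\to u(t)$ strongly in $L^{p+1}$ and weakly in $\mathcal E$. Conservation of energy then gives convergence of the $\mathcal E$ norms, hence strong convergence in $\mathcal E$. This proves both $u\in C(\mathbb R;\mathcal E)$ and the continuity of the solution map.

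*Data in $D(\mathcal H)$.* We estimate the time derivative, as in Kato's $H^2$ theory. Proposition 5.1 holds for two solutions of (5.11), with constants independent of $N$. Indeed, the extra projection preserves (5.2) and (5.4), and it disappears from (5.6).

Apply the proposition to $u^N(\cdot+h)$ and $u^N$, iterate, and let $h\to0$. This gives
$$\|\partial_tu^N(t)\|_2\le Ce^{C|t|}\big(\|\mathcal Hu_0\|_2+\|f(\Pi_Nu_0)\|_2\big).$$
By (4.3), $D(\mathcal H)\subset L^\infty$, so the right side is bounded uniformly in $N$. Hence $\partial_tu\in L^\infty_{\rm loc}L^2$.

The equation and (5.2) now give $\|u_K\|_2\lessapprox K^{-2+\mu}$, locally uniformly in time. By (4.3), $u\in L^\infty_{\rm loc}L^\infty$, and therefore $f(u)\in W^{1,\infty}_{\rm loc}(\mathbb R;L^2)$. Integrating by parts in Duhamel's formula shows that $u\in C(\mathbb R;D(\mathcal H))\cap C^1(\mathbb R;L^2)$. ∎

## References

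[B] J. Bourgain, *Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations, I*, Geom. Funct. Anal. 3 (1993).

[BDH1] A. Black, R. Drogin, F. Hernández, *Tail bounds for the Dyson series of random Schrödinger equations*, arXiv:2502.02566.

[BDH2] A. Black, R. Drogin, F. Hernández, *Self-consistent equations and quantum diffusion for the Anderson model*, arXiv:2506.06468.

[BGT] N. Burq, P. Gérard, N. Tzvetkov, *Strichartz inequalities and the nonlinear Schrödinger equation on compact manifolds*, Amer. J. Math. 126 (2004).

[CLO] A. Chapouto, J. Li, T. Oh, *Fourier restriction norm method adapted to controlled paths: stochastic wave equations*, arXiv:2607.07618.

[DJZ] F. C. De Vecchi, X. Ji, I. Zachhuber, *Stochastic Hartree NLS in 3d coming from a many-body quantum system with white noise potential*, arXiv:2505.01157.

[DW] A. Debussche, H. Weber, *The Schrödinger equation with spatial white noise potential*, Electron. J. Probab. 23 (2018).

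[G] M. Gubinelli, *Controlling rough paths*, J. Funct. Anal. 216 (2004).

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.

[GUZ] M. Gubinelli, B. Ugurcan, I. Zachhuber, *Semilinear evolution equations for the Anderson Hamiltonian in two and three dimensions*, Stoch. PDE Anal. Comput. 8 (2020).

[KT] H. Koch, D. Tataru, *A priori bounds for the 1D cubic NLS in negative Sobolev spaces*, Int. Math. Res. Not. (2007).

[L] C. Labbé, *The continuous Anderson Hamiltonian in $d\le3$*, J. Funct. Anal. 277 (2019).

[MO] A. Mouzard, E. M. Ouhabaz, *A simple construction of the Anderson operator via its quadratic form in dimensions two and three*, arXiv:2309.02821.

[MZ] A. Mouzard, I. Zachhuber, *Nonlinear Schrödinger equations with spatial white noise potential on full space for $d\le3$*, arXiv:2604.15226.

[T] J. Tropp, *User-friendly tail bounds for sums of random matrices*, Found. Comput. Math. 12 (2012).

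[TV] N. Tzvetkov, N. Visciglia, *Global dynamics of the 2d NLS with white noise potential and generic polynomial nonlinearity*, Comm. Math. Phys. 401 (2023).

[Z] I. Zachhuber, *Local and global well-posedness of 2d periodic multiplicative stochastic NLS*, arXiv:1911.01982.
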